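\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}\ }

\title[Generic scattering for the critical gKdV equation]{Generic scattering above the ground state mass for the critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $u_t+(u_{xx}+u^5)_x=0$ for data whose mass is at most slightly larger than that of the soliton. In this range Martel, Merle and Rapha\"el found a blow up regime which is stable in a weighted energy space. We prove that in the critical space $L^2$ no singularity and no soliton is stable: the data whose solution is global and scatters in both time directions form an open and dense set. The same holds in $H^s$ for $0\le s\le 1/250$, and fails for $s>1/2$. The perturbation that removes a singularity is a small wave packet which focuses inside the soliton and takes mass from it through a five wave resonance.
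\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns real solutions of the mass critical generalized Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0,\qquad x\in\RR .
\end{equation}
Kenig, Ponce and Vega \cite{KPV} solved it locally in time in $H^s$ for every $s\ge0$. We write $[0,T)$ for the forward lifespan. The flow preserves $M(u)=\int u^2$ and, in $H^1$, $E(u)=\frac12\int u_x^2-\frac16\int u^6$. The scale invariant Sobolev space is $L^2$. A solution \emph{scatters} as $t\to\pm\infty$ if it exists for these times and $W(-t)u(t)$ converges, where $W(t)=e^{-t\pa_x^3}$. The soliton $Q(x-t)$, with
\[
Q(x)=3^{\frac14}\cosh^{-\frac12}(2x),\qquad Q''+Q^5=Q,
\]
does not scatter.

Up to the mass of $Q$ the dynamics is now understood. Zhang, Liu and Li \cite{ZLL} proved that all solutions with $M(u)<M(Q)$ scatter. They also showed that at mass $M(Q)$ the only exceptions are the solitons and the minimal mass blow up solution of \cite{MMR2}. See \cite{SR} for another treatment, which includes a classification slightly above the threshold, and \cite{KKSV,DG} for earlier steps.

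Just above $M(Q)$ singularities do form \cite{Me,MM2,MM3}. Martel, Merle and Rapha\"el \cite{MMR1} described the flow from
\[
\mathcal A=\Big\{Q+\e_0:\ \|\e_0\|_{H^1}\ll1,\ \int_{y>0}y^{10}\e_0^2<1\Big\}
\]
inside a small tube
\[
\mathcal T_\alpha=\Big\{u\in L^2:\ \inf_{\la>0,\,z\in\RR}\big\|u-\la^{-\frac12}Q\big(\tfrac{\cdot-z}{\la}\big)\big\|_{L^2}<\alpha\Big\}.
\]
The solution leaves the tube, or converges locally to a soliton, or blows up with $\|u_x(t)\|_{L^2}\sim(T-t)^{-1}$. The first and third cases are open in $\mathcal A$. The second is a threshold between them \cite{MMNR}, and the first leads to scattering \cite{ZLL,SR}.

\subsection{Stability of blow up in critical problems}
One purpose of such a classification is to tell which behaviors are typical. The answer of \cite{MMR1} relies on one derivative and on decay to the right. Outside $\mathcal A$ there are many other rates \cite{MMR3}, and the singularity can form at a finite point \cite{MP1,MP2}. None of these works decides whether blow up occurs on an open subset of $L^2$, the space in which the Cauchy problem and the threshold $M(Q)$ are naturally set.

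The mass critical Schr\"odinger equation suggests that it should: in dimension two, Colliander and Rapha\"el \cite{CR} proved that log--log blow up is stable in $H^s$ for every $s>0$. The instability theorems \cite{MRS,KN} for critical equations concern special solutions which lie on a threshold.

\subsection{Statement of the results}
For \eqref{kdv} the answer is the opposite one.

\begin{theorem}[Generic scattering]\label{th1}
There exists $\delta_0>0$ such that the following holds for every $0\le s\le\frac1{250}$. In the set
\[
\{u_0\in H^s:\ M(u_0)<M(Q)+\delta_0\},
\]
the data whose solution is global and scatters as $t\to+\infty$ and as $t\to-\infty$ form an open and dense subset for the $H^s$ topology.
\end{theorem}

\noindent{\bf Comments on Theorem \ref{th1}}

\smallskip\noindent{\it 1. All singularities are unstable.} In this mass range, every blow up solution is a limit of scattering solutions, whatever its rate. This applies to the stable regime of \cite{MMR1} and to all data of negative energy.

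\smallskip\noindent{\it 2. Subcritical spaces.} The theorem allows $s>0$, so the phenomenon is not an effect of the scaling endpoint. This is a real difference with \cite{CR}.

\smallskip\noindent{\it 3. What is not proved.} We do not treat large mass. That would require a description of the large non radiating solutions, which is also missing in the problem of blow up for large data of negative energy. The exponent $\frac1{250}$ is not optimal. Some restriction on $s$ is necessary, by the next result.

\begin{proposition}[Stable blow up above $H^{1/2}$]\label{th3}
Let $s>\frac12$ and $\delta_0>0$. There is a nonempty open subset of $H^s\cap\{M<M(Q)+\delta_0\}$ on which the solution blows up in finite time, by concentrating a soliton at a scale comparable to $(T-t)^{2/5}$.
\end{proposition}

A solution with this rate was first constructed by Martel and Pilod \cite{MP1}.

Call a solution \emph{trapped} if $u(t)\in\mathcal T_\alpha$ for all $t\in[0,T)$. Theorem \ref{th1} follows from \cite{ZLL} and from the following statement, whose proof does not use \cite{ZLL}.

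\begin{theorem}[Exit is dense]\label{th2}
Let $\alpha>0$ be small enough and $0\le s\le\frac1{250}$. The set of data of trapped solutions has empty interior in $H^s$.
\end{theorem}

\noindent{\bf Notation.} Let $Lf=-f''+f-5Q^4f$, $\Lambda f=\frac12f+yf'$, $\mathcal L=\pa_yL$ and $c_Q=\frac14\int Q$. The $L^2$ product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. We set
\[
\|f\|_\beta=\|e^{\beta y}f\|,\qquad \|f\|_+=\|\min(1,e^{y/10})f\|,\qquad \|f\|_\loc=\|e^{-|y|/4}f\|,
\]
and write $L^2_\beta$, $H^k_\beta$ for the spaces with weight $e^{\beta y}$. The relation $A\sim B$ means $A\lesssim B\lesssim A$. Four universal constants are chosen in the order $T_0\gg1$, then $1\gg\alpha_0\gg\nu\gg\alpha$.

\subsection{Strategy of the proof}\quad

\smallskip\noindent\emph{(i). The soliton on a background (section 2).} A narrow soliton moves fast and runs through the radiation ahead of it. Let $\la$ be its scale, $b$ its normalized excess of mass, and $k$ the normalized height of this radiation. In rescaled time we justify, for $L^2$ solutions, the system
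\begin{equation}\label{ode}
\la_\tau/\la=k-b,\qquad b_\tau=2(k-b)b .
\end{equation}
For $k=0$ this is the system of \cite{MMR1}. Forced versions appear for specific tails in \cite{MMR3,MP1}. We use the exponential weights of Pego and Weinstein \cite{PW}, which also serve in \cite{ZLL} to isolate the mode $b$. If $b<0$ and $|b|\gg|k|$, the solution leaves the tube.

\smallskip\noindent\emph{(ii). Removing mass (section 3).} Let a packet $G$ of norm $\delta$ and frequency $\xi\gg1$ focus at a point $y_0$ of the soliton. It changes $b$ by a multiple of $Q'(y_0)\iint G^5$, which has size $\delta^5\xi^{-3/2}$ and either sign. The quadratic interaction has size at most $\delta^2\xi^{-2}$, so the quintic one dominates. Transfers from high to low frequency are familiar from ill-posedness theory, see e.g.\ \cite{BT}.

\smallskip\noindent\emph{(iii). Placing the packet in the data (sections 3 and 5).} The packet has to hit a very small target, and our bound on the sensitivity of the flow is exponential in rescaled time. We insert the packet at a late time, so far to the right that the decay of the Airy function beats this exponential. Brouwer's theorem then aims it.

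\smallskip\noindent\emph{(iv). Choosing the time (section 4).} A packet starting far away needs a high frequency and so removes little mass. We must find times at which $b$ and $k$ are smaller still. For compactly supported data we show that there are four regimes, and that each contains such times. The delicate one is blow up where the radiation vanishes.

\section{The soliton on a background}

\subsection{Linear estimates and small solutions}
On a time interval, let $S=L^5_xL^{10}_t$, $N=L^1_xL^2_t$ and
\[
\|f\|_X=\|f\|_{L^\infty_tL^2_x}+\|f\|_S+\|f\|_{L^6_tL^\infty_x}+\|f_x\|_{L^\infty_xL^2_t}.
\]
If $f_t+f_{xxx}=F_x+H$, then
\begin{equation}\label{lin}
\|f\|_X+\||\pa_x|^{\frac14}f\|_{L^4_tL^\infty_x}+\||\pa_x|^{-\frac14}f\|_{L^4_xL^\infty_t}\lesssim\|f(t_0)\|+\|F\|_N+\|H\|_{L^1_tL^2_x}.
\end{equation}
See \cite{KPV}, and \cite{MoR} for the Christ--Kiselev lemma in mixed norms. Since $\|f_1\cdots f_5\|_N\le\prod\|f_i\|_S$, one has the following standard facts \cite{KPV,KKSV}.

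\smallskip\noindent(C1) Within the lifespan, the flow is a local homeomorphism of $H^s$, $s\ge0$. A solution scatters forward if and only if $\|u\|_{S([0,T))}<\infty$. This condition is open in $L^2$.

\smallskip\noindent(C2) Suppose an interval is the union of $n$ intervals on which an approximate solution is small in $S$. Then errors in the data, in $L^2$, and in the equation, in $\pa_xN$, are amplified in $X$ by at most $e^{Cn}$, provided the result is small. The $H^1$ norm of a solution varies by at most the same factor.

\smallskip\noindent(C3) We call \emph{background} a right continuous function $w$ which solves \eqref{kdv} for $t\ge t_0$ except for jumps $j_n$ at times $t_n$, with $\|w(t_0)\|+\sum\|j_n\|$ small. For $0\le s\le2$,
\[
\||\pa_x|^sw\|_X\lesssim\|w(t_0)\|_{\dot H^s}+\textstyle\sum\|j_n\|_{\dot H^s}.
\]
For $s=\frac14$ the right side also bounds $\|w\|_{L^4_xL^\infty_t}$. In $X$, $w$ is a Lipschitz function of the data, of the jumps and of errors in $\pa_xN$, globally in time.

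\smallskip
Kato's identity reads $\frac d{dt}\int u^2\psi=\int(-3u_x^2+\frac53u^6)\psi'+\int u^2\psi'''$. For $\gamma>0$ it gives
\begin{equation}\label{kato}
\frac d{dt}\|e^{\gamma x}u\|^2\le C\big(\gamma^3+\|u\|_{L^\infty}^6\big)\|e^{\gamma x}u\|^2 .
\end{equation}

Recall that $LQ'=0$ and $L\Lambda Q=-2Q$. By \cite[Proposition 2.2]{MMR1} there is a smooth $P$, with $|P|\lesssim\min(1,e^{-y/2})$ and exponentially decaying derivatives, such that
\[
\mathcal LP=\Lambda Q,\qquad P(-\infty)=2c_Q,\qquad (P,Q)=c_Q^2,\qquad (P,Q')=0 .
\]
Let $\mathcal K=\operatorname{span}(Q',\Lambda Q,P)$. Let $\|f\|_{X_\beta}^2=\sum_{j\in\mathbb Z}e^{2\beta j}\|f\|^2_{X(j\le x\le j+1)}$, and define $N_\beta$ in the same way. Then $X_\beta\subset L^\infty_tL^2_\beta\cap L^2_tH^1_\beta$ and $L^2_tL^2_\beta\subset N_\beta$ on bounded intervals. The next lemma is proved in the Appendix.

\begin{lemma}[Weighted linear estimates]\label{lelin}
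Let $\frac1{50}\le\beta\le\frac1{10}$.

{\rm(i)} Let $f_t+f_{xxx}+(5Q^4(x-t)f)_x=(F+H)_x$ on $[0,\tau]$. Then
\[
\|f\|_{L^2_tL^2_\beta}\lesssim_\tau\|f(0)\|_\beta+\|F\|_{N_\beta}+\|H\|_{L^1_tL^2_\beta}.
\]
If $H=0$, the right side also bounds $\|f\|_{X_\beta}$.

{\rm(ii)} There are $C,\gamma_0>0$ such that $\operatorname{dist}_{L^2_\beta}(e^{t\mathcal L}f,\mathcal K)\le Ce^{-\gamma_0t}\|f\|_\beta$ for $t\ge0$.
\end{lemma}

\subsection{Decomposition of the solution}
For $u(t)\in\mathcal T_\alpha$, the implicit function theorem gives $\la(t)>0$ and $x(t)$, continuous in $u(t)$, such that $\e(t,y)=\la^{\frac12}u(t,x(t)+\la y)-Q(y)$ satisfies
\[
(\e,\Lambda Q)=(\e,Q')=0,\qquad\|\e\|\lesssim\alpha .
\]
We put $a=\la^{\frac12}$ and $b=(\e,Q)/c_Q^2$. In $H^1$, expanding the energy gives
\begin{equation}\label{energy}
\tfrac14\|\e_y\|^2\le\la^2E(u)+c_Q^2b+C\|\e\|_\loc^2 .
\end{equation}
If we rescale at some time so that $(t,\la,x)=(0,1,0)$, then $\|u-Q(x-t)\|_{X([0,10T_0])}\lesssim\alpha$ by (C2). Hence a trapped solution has $\int_0^T\la^{-3}dt=\infty$, and linear interpolation of $x(t)$ yields a curve $\bar x$ with
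\begin{equation}\label{xbar}
|\bar x-x|\le\la,\qquad 0.9\le\la^2\bar x'\le1.1 .
\end{equation}

Let $P_1$ be the even decaying solution of $LP_1=5Q^4$. Then $L(1+P_1)=1$ and $(1+P_1,Q)=c_Q$. Define the profile
\[
Y_{k,b}=c_Qk(1+P_1)+(b-k)P+c\Lambda Q,
\]
with $c$ chosen so that $(Y_{k,b},\Lambda Q)=0$. It satisfies $(Y_{k,b},Q')=0$, $(Y_{k,b},Q)=c_Q^2b$ and $\mathcal LY_{k,b}=(b-k)\Lambda Q-2cQ'$. Its limits are $c_Qk$ at $+\infty$ and $c_Q(2b-k)$ at $-\infty$. Integrating by parts in $(\mathcal LY_{k,b},Y_{k,b})=0$ gives
\begin{equation}\label{flux}
10\int Q^3Q'Y_{k,b}^2=\tfrac12\big[Y_{k,b}^2\big]_{-\infty}^{+\infty}=2c_Q^2(k-b)b .
\end{equation}

We follow $u$ along times $t_n$, and an index $n$ denotes the value at $t_n$. Given a background $w$, let
\[
\tilde w_n(t,y)=a_nw(t,x_n+\la_ny),\qquad\zeta_n=\e(t_n)-\tilde w_n(t_n).
\]
Given a rate $\beta_n$ and a real number $k_n$, let
\begin{gather*}
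r_n=\sup_{t_n\le t<t_{n+1}}\big\|e^{-|y|/40}(\tilde w_n(t)-c_Qk_n)\big\|,\qquad d_n=\|\zeta_n-(Y_{k_n,b_n}-c_Qk_n)\|_{\beta_n},\\
q_n=|k_n|+|b_n|,\qquad\rho_n=d_n+r_n+q_n^2 .
\end{gather*}
Thus $r_n$ measures how far the background is from a constant near the soliton. Note that $\|\zeta_n\|_{\beta_n}+\|\e(t_n)\|_\loc\lesssim q_n+\rho_n$.

\subsection{Modulation equations}

\begin{proposition}[One step of the flow]\label{prstep}
Let $\beta_n\in[\frac1{40},\frac1{10}]$ and assume that $\|\e(t_n)\|+\|w(t_n)\|+\|\zeta_n\|_{\beta_n}\le\alpha_0$. There are a time $t_{n+1}=t_n+\theta_n\la_n^3$, with $T_0\le\theta_n\le2T_0$, and a jump $j_{n+1}$ of $w$ at that time, with the following properties. Set $\beta_{n+1}=\beta_n$. For any $|k_n|,|k_{n+1}|\le\alpha_0$,
\begin{align}
\log(\la_{n+1}/\la_n)&=\theta_n(k_n-b_n)+O(\rho_n),\qquad x_{n+1}-x_n\sim\la_n,\label{m1}\\
b_{n+1}-b_n&=2\theta_n(k_n-b_n)b_n+O(q_n\rho_n+\rho_n^2),\label{m2}\\
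d_{n+1}&\le\tfrac14d_n+C(q_n^2+r_n+r_{n+1}).\label{m3}
\end{align}
The rescaled jump $\tilde j=a_{n+1}j_{n+1}(x_{n+1}+\la_{n+1}\cdot)$ is supported in $y\ge1$, and for every $K$,
\begin{equation}\label{m4}
\|\tilde j\|_{H^1_{\beta_n/2}}\lesssim_K(q_n+\rho_n)^K .
\end{equation}
If $\e(t_n)$ and $\tilde w_n(t_n)$ have $H^1$ norm at most $1$, then \eqref{m4} holds in $H^2_{\beta_n/2}$. Finally, \eqref{m1}--\eqref{m3} also hold with no jump and $\beta_{n+1}=\beta_n\la_{n+1}/\la_n$.
\end{proposition}

The sequence obtained by iteration will be called a \emph{decomposition} of $u$. Unless we say otherwise it uses jumps. The times and the jumps do not depend on the numbers $k_n$.

\begin{proof}
Rescale so that $(t_n,\la_n,x_n)=(0,1,0)$ and drop the index $n$. Let $y=x-t$, and write $u=Q(y)+w+\zeta$.

\step{1} Expansion. The function $\zeta$ solves $\zeta_t=\mathcal L\zeta-\pa_y(5Q^4w+\mathcal N(\zeta))$, where
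\[
\mathcal N(\zeta)=(Q+w+\zeta)^5-Q^5-w^5-5Q^4(w+\zeta).
\]
It belongs to $X_\beta$. Indeed $u-w$ solves a linear equation with potential in $L^{5/4}_xL^{5/2}_t$, whose Picard series converges in both $X$ and $X_\beta$ on short intervals. Let $\zeta^0$ solve $\zeta^0_t=\mathcal L\zeta^0-\pa_y(5Q^4c_Qk)$ with data $Y_{k,b}-c_Qk$. Explicitly,
\[
\zeta^0=Y_{k,b}-c_Qk+t(b-k)\Lambda Q+O(q)Q'\in c_QkP_1+\mathcal K .
\]
Put $\eta=\zeta-\zeta^0$ and $w'=w-c_Qk$. On each strip $j\le x\le j+1$ the functions $u-Q$, $w$ and $\zeta^0$ are $O(\alpha_0)$ in $S$. Hence $\|\mathcal N(\zeta)-\mathcal N(\zeta^0)\|_{N_\beta}\lesssim\alpha_0\|\eta\|_{X_\beta}$. Moreover
\[
|5Q^4w'+\mathcal N(\zeta^0)|\lesssim\min(1,e^{-y/2})\big(q^2+|w'|+|w'|^4\big).
\]
Placing three factors $w'$ in $L^6_tL^\infty_x$, we see that this is $O(q^2+r)$ in $L^2_tL^2_\beta$. Lemma \ref{lelin}(i) gives, on $[0,\theta]$,
\begin{equation}\label{eta}
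\|\eta\|_{X_\beta}\lesssim\rho,\qquad\|\eta(t)-e^{t\mathcal L}\eta(0)\|_\beta\lesssim q^2+r+\alpha_0d .
\end{equation}
The same argument shows $\|\zeta\|_{X_\beta}\lesssim1$ on $[0,2T_0]$. We choose $\theta\in[T_0,2T_0]$ with $\|\zeta(\theta)\|_{H^1_\beta}\lesssim1$.

If $u$ and $w$ are bounded in $H^1$, then $u^5-w^5\in L^2_tH^1_\beta$. In $L^2_\beta$ the symbol of the Airy flow contains the heat factor $e^{-3\beta t\omega^2}$, where $\omega$ is the frequency. So $\zeta$ is bounded in $L^2([T_0,2T_0];H^2_\beta)$, and we choose $\theta$ with $\|\zeta(\theta)\|_{H^2_\beta}\lesssim1$.

\step{2} The laws of $\la$ and $b$. By \eqref{eta}, up to an error $O(\rho)$ in the norm $\|e^{-|y|/10}\cdot\|$,
\[
u(t)=Q+Y_{k,b}+t(b-k)\Lambda Q+O(q)Q' .
\]
Since $Y_{k,b}$ satisfies the orthogonality conditions, for $0\le t\le\theta$ we get
\[
\log\la(t)=t(k-b)+O(\rho),\qquad x(t)=t+O(q+\rho),\qquad\|\e(t)-Y_{k,b}\|_\loc\lesssim\rho .
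\]
This proves \eqref{m1}. Now pair the equation of $\e$ with $Q$. The linear term vanishes because $LQ'=0$, and the modulation terms vanish by orthogonality. Thus
\begin{equation}\label{bid}
\la^3\frac d{dt}(\e,Q)=\int Q'\big(10Q^3\e^2+10Q^2\e^3+5Q\e^4+\e^5\big).
\end{equation}
Insert $\e=Y_{k,b}+(\e-Y_{k,b})$ and use \eqref{flux}. The terms of degree at least three are bounded by $q^3+(1+\|\e\|_{L^\infty}^3)\rho^2$. Integration in time gives \eqref{m2}.

\step{3} Change of frame. By \eqref{eta} and Lemma \ref{lelin}(ii), $\eta(\theta)=\eta^\flat+\eta'$ with $\eta^\flat\in\mathcal K$ of size $O(d)$ and
\[
\|\eta'\|_\beta\le Ce^{-\gamma_0T_0}d+C(T_0)(q^2+r+\alpha_0d).
\]
Let $\mathsf T$ be the rescaling to the frame $(\la_{n+1},x_{n+1})$. It is $O(q+\rho)$ close to the identity on the smooth profiles, so
\[
\mathsf T(Q+\zeta(\theta))-Q\in c_QkP_1+\mathcal K+\mathsf T\eta'+O_{L^2_{\beta_{n+1}}}\big((q+\rho)^2\big).
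\]
For the rate $\beta\la_{n+1}$, the norm of $\mathsf T\eta'$ is at most $2\|\eta'\|_\beta$.

To keep the rate $\beta$, let $m=|\log\la_{n+1}|\lesssim q+\rho$. Take a smooth cutoff $\chi$ equal to $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and move
\[
\tilde j=\chi(my)\big(\mathsf T(Q+\zeta(\theta))-Q\big)
\]
into the background. Its norm in \eqref{m4} is $O(e^{-c/m})$. On $|y|\le2/m$ the two weights are comparable, with an absolute constant. The region $y\le-1/m$ contributes $O(e^{-c/m})$, since $\eta'$ is uniformly locally bounded in $L^2$.

Comparing the background on $|y|\le\frac12$ in the two frames gives $|k_{n+1}-k|\lesssim r+r_{n+1}+q(q+\rho)$. Hence the function whose norm is $d_{n+1}$ lies within
\[
C\|\eta'\|_\beta+C(T_0)\big((q+\rho)^2+r+r_{n+1}\big)
\]
of $\mathcal K$, with $C$ absolute. Its products with $Q'$, $\Lambda Q$, $Q$ are $O(r_{n+1})$, and these three forms separate $\mathcal K$. Taking $T_0$ large and then $\alpha_0$ small gives \eqref{m3}.
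\end{proof}

\subsection{Collapse and exit}
We draw two consequences of the system.

\begin{lemma}[Collapse on a negative background]\label{lecol}
Let $h_*>0$ and $k_n=-h_*a_n$. Assume $h_*a_0\le\nu$ and $|b_0|+d_0\le\nu h_*a_0$. As long as $u(t_n)\in\mathcal T_\alpha$ and $r_n\le\nu h_*a_n$,
\[
|b_n|\le\tfrac1{10}h_*a_n,\qquad d_n\lesssim\nu h_*a_n,\qquad a_{n+1}^{-1}-a_n^{-1}\sim h_* .
\]
In particular $x_{n+1}-x_0\lesssim a_0/h_*$ and $t_{n+1}-t_0\lesssim a_0^5/h_*$.
\end{lemma}

\begin{proof}
We argue by induction. By \eqref{m3}, $\rho_n\lesssim\nu h_*a_n$. By \eqref{m1} and \eqref{m2}, $z_n=b_n/(h_*a_n)$ obeys
\[
z_{n+1}-z_n=-h_*a_n\big(\tfrac32\theta_n(1+z_n)z_n+O(\nu)\big).
\]
So $|z_n|\le\frac1{10}$ is preserved, and \eqref{m1} gives the rest.
\end{proof}

\begin{lemma}[A mass deficit forces exit]\label{leexit}
Let $u(0)\in\mathcal T_\alpha$ have $(\la,x)=(1,0)$ and $b=-\kappa<0$. Suppose that a solution $w_*$ of \eqref{kdv}, with $\|w_*\|\lesssim\alpha$, satisfies
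\[
\|\e(0)-w_*(0)\|_+^2\le\nu\kappa,\qquad|w_*|\le\nu\kappa\ \text{ for }\ 0\le t\le\kappa^{-\frac74},\ |x|\le(\nu\kappa)^{-1}.
\]
Then $u$ is not trapped.
\end{lemma}

\begin{proof}
Assume it is. Start a decomposition with $\beta=\frac1{10}$, $k_n=0$ and
\[
w(0)=w_*(0)+\mathbf 1_{x>0}(\e(0)-w_*(0)),
\]
so that $d_0^2\lesssim\nu\kappa$. Let $f_n=-b_n$ and $\Sigma_{l,m}=\sum_{l\le i<m}\theta_if_i$. We prove by induction on $n$ that $f_n>0$ and, for $l\le m\le n$,
\begin{equation}\label{boot}
\Big|\log\frac{f_m}{f_l}-2\Sigma_{l,m}\Big|+\Big|\log\frac{\la_m}{\la_l}-\Sigma_{l,m}\Big|\le\frac{1+\Sigma_{l,m}}{50}.
\end{equation}
This makes $f_n$ unbounded, which contradicts $f_n\lesssim\alpha$. From \eqref{boot} we get, for $m\le n$,
\[
\la_m\lesssim\kappa^{-0.52},\qquad a_m\kappa\lesssim f_m,\qquad0\le x_m\lesssim\kappa^{-1},\qquad t_{m+1}\lesssim\kappa^{-1.6}.
\]
Hence $w_*$ contributes $O(\nu f_m)$ to $r_m$.

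Let $w_*+\sigma$ be the solution with data $w(0)$ and no jumps. Then $\sigma_t+\sigma_{xxx}=F_x$ with $\|\sigma\|_X^2+\|F\|_N^2\lesssim\nu\kappa$. Call $r_m'$ the contribution of $\sigma$ to $r_m$. Consider a block of indices $J\le\Sigma_{0,m}<J+1$. On it $\la$ is comparable to its maximum $\bar\la$. Take
\[
\psi=\Psi\big((x-\bar x(t))/\bar\la\big),\qquad\Psi'(y)=\cosh^{-1}(y/20),
\]
where $\cosh^{-1}=1/\cosh$. Kato's identity and \eqref{xbar} give, over the block,
\[
\iint(\sigma_x^2+\bar\la^{-2}\sigma^2)\psi_x\lesssim\|\sigma\|_X^2+\iint|F|\,(|\sigma_x|+|\sigma|\psi_x)\lesssim\nu\kappa .
\]
Here we used $\|\sigma\psi_x\|_{L^\infty_xL^2_t}\le\|\sigma\|_{L^6_tL^\infty_x}\|\psi_x\|_{L^\infty_xL^3_t}$. The same identity with weight $\bar\la\psi_x$ bounds the total variation of $\bar\la\int\sigma^2\psi_x$ by $C\nu\kappa$. Therefore $\sum(r_m')^2\lesssim\nu\kappa$ on each block.

The same bound holds for $\rho_m'=4^{-m}d_0+\sum_{l\le m}4^{l-m}r_l'$. We claim that $\rho_m\lesssim\nu f_m+\rho_m'$. If this holds below $m$, then by \eqref{m4} the jumps contribute to $r_m$ at most
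\[
C\sum_{l<m}\big(f_l^4+(\rho_l')^4\big)\lesssim f_m^3+\kappa^2(1+\Sigma_{0,m})\lesssim\alpha f_m,
\]
and \eqref{m3} gives the claim at $m$. Now \eqref{m1} and \eqref{m2} show that $\log(f_{m+1}/f_m)-2\theta_mf_m$ and $\log(\la_{m+1}/\la_m)-\theta_mf_m$ are
\[
O\big(\nu^{\frac12}f_m+\nu^{-\frac12}(\rho_m')^2/f_m\big).
\]
The last terms sum to $O(\nu^{\frac12})$, because $f_m\gtrsim\kappa e^J$ on block $J$. This proves \eqref{boot} for $n+1$.
\end{proof}

\section{Wave packets}

\subsection{The packet}
Fix a real $g$ such that $\hat g\ge0$ is smooth, even, supported in $\frac12\le|\omega|\le10$ and positive on $1\le|\omega|\le9$. Then $|W(t)g|\lesssim\langle t\rangle^{-\frac12}$, with rapid decay outside $\frac12\le-x/t\le400$. So $(Wg)^5$ is integrable in $(t,x)$. Moreover
\begin{equation}\label{cg}
c_g=\iint(W(t)g)^5\,dx\,dt>0 .
\end{equation}
Indeed, insert $e^{-\mu t^2}$ and let $\mu\to0$. On the hyperplane $\sum\omega_i=0$ we integrate $\prod\hat g(\omega_i)\ge0$ against an approximate identity in $\sum\omega_i^3$, and $(1,5,9,-7,-8)$ is a regular zero of that function.

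The packet of size $\delta$, width $\ell$ and focus $(t_*,x_*)$ is
\begin{equation}\label{G}
G(t,x)=\delta\ell^{-\frac12}\Big(W\big(\tfrac{t-t_*}{\ell^3}\big)g\Big)\Big(\frac{x-x_*}\ell\Big).
\end{equation}
For $\ell\le1$ it satisfies $\|G\|_{H^s}\lesssim\delta\ell^{-s}$ and $\|G\|_{L^\infty_xL^2_t}\lesssim\ell$. For $t_*-t=A\ell^3$ with $A\ge1$, and every $K$,
\begin{equation}\label{Gpast}
\|G^5\|_{N((-\infty,t])}\lesssim A^{-1},\qquad\|G(t)\|_{L^2(x\le x_*+A\ell/2)}\lesssim_KA^{-K}.
\end{equation}

\begin{lemma}[The nonlinear packet]\label{lep}
Let $\ell=1$, $t_*=x_*=0$ and $\delta$ be small. Let $p$ solve \eqref{kdv} with $p=G$ at some time $-A\le0$. Uniformly in $A$,
\begin{gather}
\|p-G\|_{L^4_tL^\infty_x}+\|p-G\|_{L^4_xL^\infty_t}+\|p-G\|_{L^\infty_xL^2_t}\lesssim\delta^5,\label{p1}\\
\|p(t)\|_{L^2(x>R)}\lesssim R^{-1}\qquad(t\ge0,\ R\ge1).\label{p2}
\end{gather}
The norms of $G$ and $p$ in \eqref{p1} are $O(\delta)$.
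\end{lemma}

\begin{proof}
By (C3), the left side of \eqref{lin} is $O(\delta^5)$ for $p-G$ and for $(p-G)_x$. For $\pa_x^{-1}(p-G)$ it is at most $C\|p^5\|_{L^1_tL^2_x}\lesssim\delta\|p\|^4_{L^4_tL^\infty_x}$. Splitting into low and high frequencies, these three quantities control the norms in \eqref{p1}. A continuity argument gives \eqref{p1}, and also $\|p_x\|_{L^4_tL^\infty_x}\lesssim\delta$.

Next we use the scaling vector field, as in \cite{HN}. The function
\[
\Phi=xp-\tfrac12\pa_x^{-1}p-3t(p_{xx}+p^5)
\]
has $\Phi_x=\Lambda p+3tp_t$, so it solves $\Phi_t+\Phi_{xxx}+5p^4\Phi_x=0$. We have $\|\Phi(-A)\|\lesssim\delta$ and $\int\|p^3p_x\|_{L^\infty}dt\lesssim\delta^4$. Hence $\|\Phi(0)\|\lesssim\delta$, and so $\|xp(0)\|\lesssim\delta$. Let $\psi$ be smooth and nondecreasing, equal to $0$ for $x\le0$ and to $x^2$ for $x\ge1$. Then
\[
\frac d{dt}\int p^2\psi\lesssim\int_0^1p^2+\|p\|_{L^\infty}^4\Big(\delta^2+\int p^2\psi\Big),
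\]
and \eqref{p2} follows from \eqref{p1} and Gronwall's lemma.
\end{proof}

\subsection{Removing mass from the soliton}

\begin{proposition}\label{prkick}
Let $\xi$ be large, $\ell=\xi^{-1}$ and $\delta\sim\xi^{-\frac1{50}}$. Let $1\le t_*\le7T_0$ and $|x_*-t_*-1|\le\frac12$. Let $w_*$ be a solution of \eqref{kdv} with $\|w_*\|\lesssim\alpha$ and
\begin{equation}\label{k1}
\|\pa_xw_*(0)\|\le\xi^{-2.1},\qquad|w_*|\le\xi^{-\frac{13}8}\ \text{ for }\ 0\le t\le\xi^3,\ |x|\le\xi^{\frac{13}8}.
\end{equation}
Suppose that $u(0)=Q+w_*(0)+G(0)+v$ with $\|v\|\lesssim\alpha$ and
\begin{equation}\label{k2}
\|v\|_+\le\xi^{-\frac56},\qquad|(u(0)-Q,Q)|\le\xi^{-\frac{13}8}.
\end{equation}
Then $u$ is not trapped. How large $\xi$ must be depends on the constants in $\delta\sim\xi^{-\frac1{50}}$.
\end{proposition}

\begin{proof}
We work on $[0,t_*+2]$, and $Q$ stands for $Q(x-t)$. Put $\kappa_0=\delta^5\xi^{-\frac32}\sim\xi^{-\frac85}$.

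\step{1} The radiation. Let $p$ and $w$ be the solutions with data $G(0)$ and $w_*(0)+G(0)+v\mathbf 1_{x>0}$. By Lemma \ref{lep} and scaling,
\[
\|p\|_{L^4_tL^\infty_x}\lesssim\delta\xi^{-\frac14},\qquad\|p\|_{L^4_xL^\infty_t}\lesssim\delta\xi^{\frac14},\qquad\|p\|_{L^\infty_xL^2_t}\lesssim\delta\xi^{-1}.
\]
Also $\|w_*\|^4_{L^4_xL^\infty_t}\lesssim\xi^{-2.1}$ and $|w_*|\le\xi^{-1}$. Placing four factors in $L^4_xL^\infty_t$ and one in $L^\infty_xL^2_t$, we find $\|w_*^4p\|_N+\|w_*p^4\|_N\lesssim\xi^{-0.85}$. Therefore, for $0<\beta\le\frac1{10}$,
\begin{equation}\label{w}
\begin{gathered}
\|w-w_*-p\|_X+\|e^{-|x|/10}w\|_{L^2_{t,x}}\lesssim\xi^{-\frac56},\\
\|w\|_{L^4_tL^\infty_x}+\|Qw^4\|_{N_\beta}\lesssim\xi^{-\frac14}.
\end{gathered}
\end{equation}

\step{2} The response of the soliton. The function $\zeta=u-Q-w$ solves the equation of Lemma \ref{lelin}(i), with a source that splits as
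\[
|F|\lesssim|\zeta|^5,\qquad|H|\lesssim Q(|w|+w^4)+w^4|\zeta|+Q\zeta^2 .
\]
We have $\|\zeta\|_X\lesssim\alpha$ and $\|\zeta(0)\|_{1/10}\le\xi^{-\frac56}$. By H\"older's inequality, $\|\zeta(0)\|_{1/50}\le\xi^{-\frac16}$. First estimate the whole source in $N_\beta$ and absorb the terms containing $\zeta$. This gives
\[
\|\zeta\|_{X_{1/50}}\lesssim\xi^{-\frac16},\qquad\|\zeta\|_{X_{1/10}}\lesssim\xi^{-\frac14}.
\]
Consequently $\|F\|_{N_{1/10}}\lesssim\|\zeta\|^5_{X_{1/50}}\lesssim\xi^{-\frac56}$. By \eqref{w}, $\|H\|_{L^1_tL^2_{1/10}}\lesssim\xi^{-\frac56}+\alpha\|\zeta\|_{L^2_tL^2_{1/10}}$. Hence
\begin{equation}\label{z}
\|\zeta\|_{L^2_tL^2_{1/10}}\lesssim\xi^{-\frac56}.
\end{equation}
By \eqref{w}, \eqref{z} and \eqref{p2}, there is $t'\in[t_*+1,t_*+2]$ with
\begin{equation}\label{after}
\|(u-Q-w_*)(t')\|_+\lesssim\xi^{-\frac56}.
\end{equation}

\step{3} The transfer. Let $z=u-Q$, and use the measure $e^{-|x|}dx\,dt$. Then $\|z\|_{L^2}^2\lesssim\xi^{-\frac53}=o(\kappa_0)$ and $\|G\|_{L^5}^5\lesssim\kappa_0$. We claim that $\|z-G\|_{L^5}^5=o(\kappa_0)$. By \eqref{p1} and scaling,
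\[
\|p-G\|_{L^5}^5\lesssim\|p-G\|^2_{L^\infty_xL^2_t}\|p-G\|^3_{L^4_xL^\infty_t}\lesssim\delta^{25}\xi^{-\frac54}\sim\xi^{-\frac74}.
\]
Since $X\subset L^8_{t,x}$, we have $\|\zeta\|_{L^5}^5\le\|\zeta\|_{L^2}\|\zeta\|^4_{L^8}\lesssim\xi^{-\frac{11}6}$. The terms $w_*$ and $w-w_*-p$ are smaller. This proves the claim. By interpolation, $\|z\|_{L^3}^3+\|z\|_{L^4}^4=o(\kappa_0)$.

Identity \eqref{bid} also holds for $z$, without modulation. The measure $\kappa_0^{-1}G^5\,dx\,dt$ concentrates at $(t_*,x_*)$ with total mass $c_g$. So, by \eqref{k2},
\[
(z(t'),Q)=\iint Q'(x-t)G^5+o(\kappa_0)=\big(c_gQ'(x_*-t_*)+o(1)\big)\kappa_0 .
\]
Here $Q'(x_*-t_*)\le-c<0$. By \eqref{after}, modulation at time $t'$ moves the parameters by $O(\xi^{-\frac56})$. It preserves \eqref{after} and changes the product with $Q$ by $O(\xi^{-\frac53})$. Thus $b(t')=-\kappa$ with $\kappa\sim\xi^{-\frac85}$, and Lemma \ref{leexit} applies at time $t'$.
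\end{proof}

\subsection{Transport to the initial time}

\begin{lemma}\label{letr}
Let $u$ be trapped, with $u_0\in C_c^\infty$. There is $C_u$ with the following property. Let $t_0<T$ and $n\ge1+\int_0^{t_0}\la^{-3}dt$. Let $f$ satisfy $\|f\|\le\alpha$ and $\|f\|_{H^1}\le e^n$, and be supported in
\[
x\ge D=C_u(1+t_0)^{\frac13}n^{\frac23}.
\]
Then the solution with $\tilde u(t_0)=u(t_0)+f$ exists on $[0,t_0]$, and
\[
\|\tilde u(0)-u_0\|_{H^s}\lesssim\|f\|_{H^s}+e^{-n}\qquad(0\le s\le\tfrac12).
\]
\end{lemma}

\begin{proof}
The interval $[0,t_0]$ splits into $O(n)$ pieces on which $u$ is small in $S$, and $\int_0^{t_0}\|u\|^6_{L^\infty}\lesssim n$. Also $t_0+\sup\|u\|_{H^1}\le e^{Cn}$. Let $p$ be the small solution with $p(t_0)=f$. Apply \eqref{kato}, with $\gamma=(n/(1+t_0))^{\frac13}$, to $u$ and to $p(t_0-t,-x)$. On $[0,t_0]$ this gives
\[
\|u(t)p(t)\|_{L^1}\le\|e^{\gamma x}u\|\,\|e^{-\gamma x}p\|\le e^{Cn-\gamma D}=e^{(C-C_u)n}.
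\]
We interpolate with $\|up\|_{L^4_xL^\infty_t}\le e^{Cn}$, and obtain
\[
\|(u+p)^5-u^5-p^5\|_N\lesssim\|up\|_{L^{5/2}_xL^5_t}\big(\|u\|_S+\|p\|_S\big)^3\le e^{(C-C_u/5)n}.
\]
By (C2), $\tilde u(0)-u_0-p(0)$ is at most $e^{(C-C_u/5)n}$ in $L^2$ and $e^{Cn}$ in $H^1$. Take $C_u$ large, interpolate, and use $\|p(0)\|_{H^s}\lesssim\|f\|_{H^s}$.
\end{proof}

\section{Trapped solutions with compactly supported data}

We shall use the following result of \cite[Theorem 1.2 and Proposition 4.1]{MMR1}. Suppose a solution starts in $\mathcal A$, remains in the tube, and has $\la\to0$. Then $T<\infty$, and for parameters asymptotic to ours,
\begin{equation}\label{mmr}
\la\sim T-t,\qquad\|\e\|_+\lesssim\la,\qquad|(\e,Q)|\lesssim\la^2 .
\end{equation}
The last two bounds restate the estimate $|b|+\mathcal N_2\lesssim\la^2$ of that paper.

\begin{proposition}[The four regimes]\label{prclass}
Let $u$ be trapped, with $u_0\in C_c^\infty$. One of the following holds, with constants depending on $u$.

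\smallskip\noindent{\bf(S)} $T=\infty$, $\la\sim1$, and $\|\e(t_n)\|_+\lesssim1/t_n$ along a sequence $t_n\to\infty$.

\smallskip\noindent{\bf(M)} $T<\infty$ and \eqref{mmr} holds.

\smallskip\noindent{\bf(F)} $T<\infty$, and $u$ has a decomposition with $\beta=\frac1{20}$ whose background is bounded in $H^2$ and is $O(\alpha)$ in $L^2$. Let $h_n=w(t_n,x_n)/c_Q$ and $k_n=a_nh_n$. Along a subsequence, $a_n\to0$,
\begin{equation}\label{F}
\int_0^{t_n}\la^{-3}dt\lesssim a_n^{-2}|\log a_n|,\qquad|b_n|+d_n\lesssim a_n^2|\log a_n|,
\end{equation}
and either {\bf(F1)} $h_n\to-h_*<0$, or {\bf(F2)} $|h_n|\le a_n^{0.499}$.
\end{proposition}

\begin{proof}
\step{1} The case $\la^*=\limsup_{t\to T}\la>0$. Here $T=\infty$. On an interval where $\la\le\bar\la$, let $\psi=e^{(x-\bar x(t))/2\bar\la}$ and $I=\int u^2\psi$. The weighted Gagliardo--Nirenberg inequality gives
\[
\int u^6\psi\lesssim\la^{-2}+\alpha^4\int(u_x^2+\la^{-2}u^2)\psi .
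\]
So Kato's identity yields $I'\le\bar\la^{-1}\la^{-2}(C-\frac14I)$, with $C$ universal. Thus $I\lesssim1$ in two situations: at late times, if $\la^*<\infty$ and $\bar\la=1.01\la^*$; and until $\la$ first reaches $\bar\la$, if $\bar\la$ is large. If in addition $\la\ge\frac34\bar\la$, then H\"older's inequality gives $\|\e\|_{1/20}\lesssim\alpha^{2/3}$.

At such a time, start a decomposition with $w=0$, $k_n=0$, $\beta_0=\frac1{20}$ and no jumps. As long as $\frac23\le\la_n/\la_0\le\frac32$, \eqref{m2} and \eqref{m3} give
\[
d_n\lesssim2^{-n}d_0+b_n^2,\qquad b_{n+1}-b_n\le-b_n^2+C4^{-n}d_0^2 .
\]
Lemma \ref{leexit} with $w_*=0$ gives $b_n\ge-C4^{-n}d_0^2$. Hence $|b_n|+d_n\lesssim1/n$ and $\sum b_n^2\lesssim\alpha$. By \eqref{m1}, $\la\le1.1\la_0$ on these steps.

So $\la$ cannot rise from $0.8\bar\la$ to $0.95\bar\la$ while staying above $0.8\bar\la$. This excludes $\la^*=\infty$, and shows that $0.8\bar\la\le\la\le\bar\la$ at late times. The decomposition then continues forever, and (S) holds.

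\step{2} Regularity of the background when $\la\to0$. Choose a late time $t_0$ with $\la\le\la(t_0)$ afterwards and $\la(t_0)^2|E|\le\alpha$. In this step we rescale so that $\la(t_0)=1$. By \eqref{energy}, $\|\e\|_{H^1}\lesssim\alpha^{\frac12}$ from then on. Start a decomposition with $\beta=\frac1{20}$, $k_n=0$ and $\zeta_0=0$. We prove by induction that, for a universal $K_0$,
\begin{equation}\label{st1}
\textstyle\sum_{m\le n}\|j_m\|_{H^2}\le\alpha,\qquad|b_n|\le K_0\alpha^{\frac12}a_n .
\end{equation}
These bounds give $\|w\|_{H^1}\lesssim\alpha^{\frac12}$, hence $r_n\lesssim\alpha^{\frac12}a_n$. By \eqref{m3}, $\rho_n\lesssim\alpha^{\frac12}a_n$, with a constant independent of $K_0$. By \eqref{m1} and \eqref{m2},
\[
\frac{b_{n+1}}{a_{n+1}}-\frac{b_n}{a_n}=\frac{-\frac32\theta_nb_n^2+O(|b_n|\rho_n+\rho_n^2)}{a_n}.
\]
This preserves the upper bound on $b_n$ if $K_0$ is large. The lower bound follows from \eqref{energy}.

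It remains to sum the jumps. In rescaled variables the background is bounded in $H^1$, hence $\frac13$-H\"older in time with values in $L^2$. Therefore $r_n^9\lesssim\int_{t_n}^{t_{n+1}}\|w\|^6_{L^\infty}dt$, and $\sum r_n^9\lesssim1$. By \eqref{m2},
\[
b_{n+1}|b_{n+1}|^7-b_n|b_n|^7\le-|b_n|^9+C\rho_n^9 .
\]
With \eqref{m3}, this gives $\sum(|b_n|+\rho_n)^9\lesssim1$. Then \eqref{m4} yields
\begin{equation}\label{jump}
\|j_{n+1}\|_{H^2}\lesssim\la_n^{-2}\|\tilde j\|_{H^2_{1/40}}\lesssim\alpha^2\la_n^{11}(|b_n|+\rho_n)^9,
\end{equation}
which closes \eqref{st1}. By (C3), $w$ is bounded in $H^2$.

We return to the original units, and constants may now depend on $u$. We have $|b_n|+\rho_n\lesssim a_n$. Since $t_0$ is late, $t_n-t_m$ is much smaller than $x_n-x_m$. So \eqref{kato} with $\gamma=40$ and \eqref{jump} give
\begin{equation}\label{wdec}
\|e^{40(x-x_n)}w(t_n)\|\lesssim e^{-20x_n}+\sum_{m\le n}\la_m^{11}e^{-20(x_n-x_m)}.
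\end{equation}

\step{3} The case where $\la_ne^{x_n}$ is unbounded. Choose $n$ large with $\la_me^{x_m}\le\la_ne^{x_n}$ for all $m\le n$. Since $x_{m+1}-x_m\sim\la_m$, the right side of \eqref{wdec} is $O(\la_n^{10})$. Also $\|\zeta_n\|_\beta\to0$. Hence $\int_{y>0}y^{10}\e^2(t_n)$ is small, $Q+\e(t_n)\in\mathcal A$, and (M) holds.

\step{4} The case $\la_n\lesssim e^{-x_n}$. Then $T<\infty$, and \eqref{wdec} gives $|h_n|\lesssim e^{-x_n}$. A solution bounded in $H^2$ is Lipschitz in $x$ and $\frac12$-H\"older in $t$. So, with the new choice $k_n=a_nh_n$,
\[
r_n\lesssim a_n^3,\qquad|h_{n+1}-h_n|\lesssim\la_n .
\]
Let $\bar q_n=q_n+a_n^{3/2}\lesssim a_n$. The increments of $b_n$ and $k_n$ are $O(a_n^2)$, so $\bar q_{n+1}/\bar q_n\to1$. By \eqref{m3}, $\rho_n\lesssim\bar q_n^2$. The series $\sum k_n^2$ and $\sum a_n^3$ converge, and \eqref{m2} gives $b_{n+1}-b_n\le-b_n^2+C(k_n^2+\bar q_n^3)$. Hence $\sum q_n^2<\infty$.

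Let $B_n=b_n/\la_n^2$. From \eqref{m1} and \eqref{m2},
\begin{gather*}
|B_{n+1}-B_n|\lesssim\frac{\bar q_n^3}{\la_n^2}\lesssim\frac{|h_n|^3}{a_n}+q_n^2|B_n|+1,\\
\frac{h_{n+1}|h_{n+1}|}{\la_{n+1}}-\frac{h_n|h_n|}{\la_n}=-\theta_n\frac{|h_n|^3}{a_n}+O(q_n^2|B_n|+1).
\end{gather*}
We sum the first relation and use the second to bound $\sum|h_m|^3/a_m$. This gives
\[
|B_n|\lesssim1+n+\la_n^{-1}+\sum_{m<n}q_m^2|B_m| .
\]
Call $n$ a \emph{record} if $\la_n\le\la_m$ for all $m\le n$. There are infinitely many records. At a record, $n\la_n\lesssim x_n-x_0\lesssim|\log a_n|$, and Gronwall's lemma gives \eqref{F}. Since $\la_n\le\la_{n-1}$, \eqref{m1} also gives $k_n\le b_n+Ca_n^2$. Thus $h_n\le Ca_n|\log a_n|$.

If $h_n\ge-a_n^{0.499}$ at infinitely many records, we are in case (F2). Otherwise, apply Lemma \ref{lecol} from a late record $n$, with $h_*=|h_n|$. Its hypotheses persist, because
\[
|h_m-h_n|\lesssim x_m-x_n\lesssim a_n/|h_n|=o(|h_n|).
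\]
So $h_m$ converges to a negative limit, which is case (F1).
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{th2}}
Assume that all data in a nonempty open set $\mathcal U\subset H^s$ are trapped. Choose $u_0\in\mathcal U\cap C_c^\infty$ and apply Proposition \ref{prclass}. In each regime we add to $u$, at some time $t_0$, a packet \eqref{G} with
\[
\xi\to\infty,\qquad\delta=\xi^{-\frac1{50}},\qquad\ell=\la_*/\xi\gtrsim\xi^{-\frac{13}3}.
\]
Here $\la_*$ is the scale at which we intend to hit the soliton. Since $s\le\frac1{250}$, we have $\|G\|_{H^s}\to0$.

Suppose that $(t_*-t_0)/\ell^2\gg D$, with $D$ as in Lemma \ref{letr}. By \eqref{Gpast}, cutting off $G(t_0)$ smoothly to $x\ge D$ changes it by $O(\xi^{-10})$ in $L^2$. Let $f$ be the result. By Lemma \ref{letr}, the solution with $\tilde u(t_0)=u(t_0)+f$ starts in $\mathcal U$, so it is trapped.

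\step{1} Regimes (S) and (M). Take $\la_*=\la(t_0)$, $t_*=t_0+\la_*^3$ and $x_*=x(t_0)+2\la_*$. Then $(t_*-t_0)/\ell^2=\xi^2\la_*$.

In case (S), let $t_0=t_n$ and $\xi=t_0^{0.55}$. Then $D\sim t_0\ll\xi^2\la_*$, and $\|\e(t_0)\|_+\lesssim t_0^{-1}\ll\xi^{-13/8}$.

In case (M), let $t_0\to T$ and $\xi=\la_*^{-1.18}$. Then $D\sim\la_*^{-4/3}\ll\xi^2\la_*$, while $\la_*\ll\xi^{-5/6}$ and $\la_*^2\ll\xi^{-13/8}$.

In both cases $\tilde u$ is trapped. After rescaling, it satisfies the hypotheses of Proposition \ref{prkick} with $w_*=0$. This is a contradiction.

\step{2} Regime (F): aiming the packet. Let $t_0$ be one of the times in \eqref{F}, and restart the indices there.

In case (F1) we fix $t_0$ late enough, let $\xi\to\infty$, and set
\[
\la_*=\xi^{-\frac{10}3},\qquad\Theta_*=\xi^5,\qquad\tau=0,\qquad f=G(t_0).
\]
The solution with $\tilde u(t_0)=u(t_0)+f$ is trapped, by (C1).

In case (F2) we let $t_0\to T$, and set
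\[
\xi=a_0^{-0.92},\qquad\la_*=a_0^2,\qquad R=a_0^{-1.498},\qquad\Theta_*=R/\la_*,\qquad\tau=\tfrac12R\la_*^3 .
\]
Then $\tau/\ell^2\sim a_0^{-1.338}$, whereas \eqref{F} allows $D\sim(a_0^{-2}|\log a_0|)^{2/3}$. So the cut off packet gives a trapped solution $\tilde u$ whenever $t_*\ge t_0+\tau$.

In both cases let $(t_*,x_*)$ range over $\mathcal B=[t_0+\tau,t_0+1]\times[x_0,x_0+1]$. From now on $\la$ and $x$ refer to $\tilde u$. Define $\bar t$ by
\[
\int_{t_0}^{\bar t}(\la^{-3}+\la^{-4})\,dt=\Theta_* .
\]
This time exists because $\tilde u$ is trapped, and it is continuous in $(t_*,x_*)$. Map $(t_*,x_*)$ to the point of $\mathcal B$ nearest to $(\bar t,\,x(\bar t)+\la(\bar t))$. By Brouwer's theorem this map has a fixed point, which we now take. Then
\begin{equation}\label{fp}
t_*\ge\min(\bar t,t_0+1),\qquad x_*\ge\min(x(\bar t),x_0+1).
\end{equation}

\step{3} Regime (F): the flow before the impact. Start a decomposition of $\tilde u$ with background $w(t_0)+f$. Let $n_*$ be the last index with $t_{n_*+2}\le\bar t$. Let $w_*$ be the background with the same jumps and with data $w(t_0)$. Let $w^0$ be the solution with data $w(t_0)$ and no jumps. By the $H^2$ bound,
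\begin{equation}\label{w0}
|w^0(t,x)-c_Qh_0|\lesssim|x-x_0|+|t-t_0|^{\frac12}.
\end{equation}

We argue by induction on $n\le n_*$. The estimates below ensure that $\la_n\gtrsim\la_*$, $t_{n+2}\le t_0+\frac12$ and $x_n\le x_0+\frac12$, and that $w_*$ is bounded in $H^1$. By \eqref{fp}, $x_n\le x_*$, and $t_*-t\ge\la_n^3\gtrsim\xi^3\ell^3$ for $t\le t_{n+1}$. So \eqref{Gpast} shows that $G$ contributes $O(\xi^{-10})$ to $r_n$. It changes the initial parameters by no more than that. By (C3) and \eqref{Gpast}, on $[t_0,t_{n+1}]$ the background of $\tilde u$ differs from $w_*+G$ in $X$ by at most
\begin{equation}\label{err}
C\big(\|w_*^4G\|_N+\|G^5\|_N+\xi^{-10}\big)\lesssim\ell+\xi^{-3}\lesssim\xi^{-3}.
\end{equation}

In case (F1), use Lemma \ref{lecol} with $k_n=-h_*a_n$. By \eqref{m4} the jumps sum to $O(a_0^3)$ in $H^1$, so $w_*-w^0$ is uniformly small. By \eqref{w0} and \eqref{err}, $r_n\le\frac\nu2h_*a_n+C\xi^{-3}$ if $t_0$ was fixed late enough. The lemma gives $\sum_{m\le n}\la_m^{-1}\sim a_n^{-3}$ once $a_n\le a_0/2$. So the definition of $\bar t$ keeps $a_n\gtrsim\xi^{-5/3}$, and the induction closes. At $n=n_*$ we get
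\[
\la_n\sim\la_*,\qquad|b_n|+\|\zeta_n\|_++a_n\|w_*\|_{L^\infty}\lesssim\xi^{-\frac53}.
\]

In case (F2), take $k_n=0$. The induction hypothesis is $\la_n=\la_*(1+o(1))$ and $|b_n|+\rho_n\lesssim a_0^{1.499}$. It implies $n\lesssim R$ and $x_n-x_0\lesssim a_0^{0.502}$, and the jumps sum to $O(a_0^{10})$ in $H^1$. Then \eqref{w0} and \eqref{err} give $r_n\lesssim a_0^{1.499}$. Since $Ra_0^{1.499}\to0$, \eqref{m1}--\eqref{m3} close the induction. Here $\xi^{-13/8}=a_0^{1.495}$. The region in \eqref{k1} has width $O(a_0^{0.505})$ and duration $O(a_0^{3.24})$ in the original variables. On it, \eqref{w0} gives $a_n|w_*|\lesssim a_0^{1.499}$.

\step{4} Regime (F): conclusion. In both cases $\bar t-t_{n_*}\in[1,7T_0]\la_{n_*}^3$. The bounds of step 3 place $(\bar t,x(\bar t)+\la(\bar t))$ in $\mathcal B$, so this point equals $(t_*,x_*)$. Rescale to the frame at time $t_{n_*}$, and continue $w_*$ without further jumps. In this frame $|x_*-t_*-1|\lesssim\alpha$, and the packet has frequency $\la_{n_*}/\ell\sim\xi$. Moreover $\|\pa_xw_*\|\lesssim\la_*\ll\xi^{-2.1}$. The remaining conditions in \eqref{k1} and \eqref{k2} follow from step 3 and \eqref{err}. By Proposition \ref{prkick}, $\tilde u$ is not trapped. This contradiction proves Theorem \ref{th2}.\qed

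\subsection{Proof of Theorem \ref{th1}}
We use three known results.

(a) For $m<M(Q)$, the norm $\|u\|_{S(\RR)}$ is bounded among solutions with $M(u)\le m$ \cite[Theorem 1.5]{ZLL}.

(b) A solution of mass $M(Q)$ whose $S$ norm is infinite in both time directions is a soliton, up to sign \cite[Theorem 1.9]{ZLL}.

(c) Suppose $\limsup M(u_n)\le M(Q)$, and the $S$ norms of $u_n$ before and after $t_n$ both tend to infinity. Then a subsequence of $u_n(t_n)$ converges in $L^2$ modulo translation and scaling. This is the Palais--Smale property of \cite[Section 5]{KKSV}, which applies by (a) and \cite{Do}.

By (C2), the limit in (c) generates a solution as in (b). Hence there are $\delta_0>0$ and $K$ such that $\pm u(t)\in\mathcal T_\alpha$ whenever
\[
M(u)<M(Q)+\delta_0,\qquad\|u\|_{S([0,t])}>K,\qquad\|u\|_{S([t,T))}=\infty .
\]

Suppose that no solution scatters forward on some nonempty open subset of $H^s\cap\{M<M(Q)+\delta_0\}$. Pick one such solution $u$ and a time $t_1$ with $\|u\|_{S([0,t_1])}>K$. Changing sign if needed, $u(t_1)\in\mathcal T_\alpha$. By (C1), the flow at time $t_1$ maps a small neighborhood of $u(0)$ onto an open set. All data in that set are trapped, since the sign cannot change. This contradicts Theorem \ref{th2}.

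So forward scattering is dense, and it is open by (C1). The symmetry $u(t,x)\mapsto u(-t,-x)$ gives the same for backward scattering. The intersection of the two sets is open and dense.\qed

\subsection{Proof of Proposition \ref{th3}}
We may assume $s\le1$. Fix $w_0\in C_c^\infty$, very small in $L^2$, with $w_0(0)=-c_Qh_*<0$. For small $a_0>0$, put $k_0=-h_*a_0$ and
\[
u_0=w_0+a_0^{-1}(Q+\zeta)(\cdot/a_0^2),\qquad\zeta(y)=\chi(a_0y+3)\big(Y_{k_0,0}(y)-c_Qk_0\big),
\]
with $\chi$ as in section 2. Then $M(u_0)\to M(Q)+M(w_0)$ as $a_0\to0$. With background $w_0$ we have $|b_0|+d_0=o(a_0)$. These properties survive if a sufficiently small element of $H^s$ is added to both $u_0$ and $w_0$.

Apply Lemma \ref{lecol}. The solution stays in the tube, because $\|\e\|^2=M(u)-M(Q)-2c_Q^2b$. The jumps sum to $O(a_0^3)$ in $H^1$. So the background is bounded in $H^s$ and close in $L^2$ to the smooth solution with data $w_0$. Since $s>\frac12$, it is also close in $L^\infty$. Hence $r_n\le\nu h_*a_n$ for all $n$. The lemma gives $a_n\sim1/n$ and $T-t_n\sim a_n^5$, that is, $\la\sim(T-t)^{2/5}$.\qed

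\appendix
\section{Proof of Lemma \ref{lelin}}

(i) First omit the potential and take $H=0$. Let the data and $F$ be supported in $j\le x\le j+1$. On the strips of index $i\le j+2$, use \eqref{lin}. On the strips $i\ge j+3$, the Airy kernel and its derivatives are $O(e^{-c(i-j)^{3/2}})$ for $0<t\le\tau$. After multiplication by $e^{\beta(i-j)}$ these bounds are summable in $i-j$, which gives the $X_\beta$ estimate. The potential is absorbed on short intervals, since $\|Q^4f\|_{N_\beta}\lesssim\|f\|_{L^2_tL^2_\beta}$.

For general $H$, the factor $e^{-3\beta t\omega^2}$ and Plancherel's theorem bound the free response $f_1$ to $H_x$ in $L^2_tL^2_\beta$ by $\|H\|_{L^1_tL^2_\beta}$. The remainder has source $F-5Q^4f_1\in N_\beta$.

(ii) We follow \cite{PW}. The semigroup of $\pa_y-\pa_y^3$ has norm $e^{-\beta(1-\beta^2)t}$ on $L^2_\beta$. By parabolic smoothing and the decay of $Q$, $e^{t\mathcal L}$ differs from it by a compact operator. So $e^{t\mathcal L}$ is quasi-compact \cite[Section V.3]{EN}. It suffices to show that $0$ is the only eigenvalue with $\Re\sigma\ge0$, with generalized eigenspace $\mathcal K$. Uniformity in $\beta$ then follows by interpolation.

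Let $\mathcal Lf=\sigma f$ with $0\ne f\in L^2_\beta$ and $\Re\sigma\ge0$. At infinity, solutions behave like $e^{\mu y}$ with $\mu-\mu^3=\sigma$. One root has $\Re\mu\le-1$. The other two have $\Re\mu\ge0$, with equality only if $\Re\sigma=0$. Thus $f$ decays exponentially at $+\infty$. If $\sigma\ne0$, then $(f,Q)=0$.

Suppose $\Re\sigma>0$. Then $f$ also decays at $-\infty$, and conservation of $(Lf,\bar f)$ by the linear flow forces $(Lf,\bar f)=0$. On $Q^\perp$ the form of $L$ is nonnegative, with null space $\operatorname{span}(Q',\Lambda Q)$ \cite{We}. So $f\in\mathcal K$, which is impossible.

Suppose $\sigma=i(\omega+\omega^3)\ne0$. Then $f=ce^{i\omega y}+o(1)$ at $-\infty$. The quantity $|Lf|^2+2\Re(\sigma f\bar f')$ is constant in $y$. It vanishes at $+\infty$ and equals $|c|^2(1+\omega^2)(1+3\omega^2)$ at $-\infty$. So $c=0$, and $\Re(e^{\sigma t}f)$ solves $v_t=\mathcal Lv$, is bounded in $H^1$, and is uniformly localized for $t\in\RR$. By the linear Liouville theorem \cite[Theorem 1]{Ma}, such a solution is a constant multiple of $Q'$. This is again impossible.

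If $\sigma=0$, then $Lf=0$ and $f$ is a multiple of $Q'$. The Jordan chain $Q'$, $\Lambda Q$, $P$ stops at $P$, because the range of $\mathcal L$ is orthogonal to $Q$ and $(P,Q)\ne0$.\qed

\begin{thebibliography}{99}
\bibitem{BT} I. Bejenaru and T. Tao, Sharp well-posedness and ill-posedness results for a quadratic non-linear Schr\"odinger equation, J. Funct. Anal. 233 (2006).
\bibitem{CR} J. Colliander and P. Rapha\"el, Rough blowup solutions to the $L^2$ critical NLS, Math. Ann. 345 (2009).
\bibitem{Do} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).
\bibitem{DG} B. Dodson and C. Gavrus, Instability of the soliton for the focusing, mass-critical generalized KdV equation, arXiv:2012.00929.
\bibitem{EN} K.-J. Engel and R. Nagel, One-parameter semigroups for linear evolution equations, Springer, 2000.
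\bibitem{HN} N. Hayashi and P. I. Naumkin, Large time asymptotics of solutions to the generalized Korteweg--de Vries equation, J. Funct. Anal. 159 (1998).
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle, Comm. Pure Appl. Math. 46 (1993).
\bibitem{KKSV} R. Killip, S. Kwon, S. Shao and M. Visan, On the mass-critical generalized KdV equation, Discrete Contin. Dyn. Syst. 32 (2012).
\bibitem{KN} J. Krieger and J. Nahas, Instability of type II blow up for the quintic nonlinear wave equation on $\RR^{3+1}$, arXiv:1212.4628.
\bibitem{Ma} Y. Martel, Linear problems related to asymptotic stability of solitons of the generalized KdV equations, SIAM J. Math. Anal. 38 (2006).
\bibitem{MM2} Y. Martel and F. Merle, Stability of blow-up profile and lower bounds for blow-up rate for the critical generalized KdV equation, Ann. of Math. 155 (2002).
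\bibitem{MM3} Y. Martel and F. Merle, Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation, J. Amer. Math. Soc. 15 (2002).
\bibitem{MMNR} Y. Martel, F. Merle, K. Nakanishi and P. Rapha\"el, Codimension one threshold manifold for the critical gKdV equation, arXiv:1502.04594.
\bibitem{MMR1} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical gKdV equation I: dynamics near the soliton, Acta Math. 212 (2014); arXiv:1204.4625.
\bibitem{MMR2} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical gKdV equation II: minimal mass dynamics, J. Eur. Math. Soc. 17 (2015).
\bibitem{MMR3} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical gKdV equation III: exotic regimes, Ann. Sc. Norm. Super. Pisa 14 (2015).
\bibitem{MP1} Y. Martel and D. Pilod, Finite point blowup for the critical generalized Korteweg--de Vries equation, arXiv:2107.00268.
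\bibitem{MP2} Y. Martel and D. Pilod, Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation, arXiv:2601.20801.
\bibitem{Me} F. Merle, Existence of blow-up solutions in the energy space for the critical generalized KdV equation, J. Amer. Math. Soc. 14 (2001).
\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, The instability of Bourgain--Wang solutions for the $L^2$ critical NLS, arXiv:1010.5168.
\bibitem{MoR} L. Molinet and F. Ribaud, Well-posedness results for the generalized Benjamin--Ono equation with small initial data, J. Math. Pures Appl. 83 (2004).
\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, Comm. Math. Phys. 164 (1994).
\bibitem{We} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).
\bibitem{ZLL} L. Zhang, B. Liu and X. Li, Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation, arXiv:2612.38846.
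\bibitem{SR} Scattering and soliton resolution for the $L^2$-critical gKdV equation below and near the ground-state mass, preprint, arXiv:2612.48745.
\end{thebibliography}

\end{document}
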